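\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{con}{Conventions}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
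\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Ver}{\mathrm{Ver}}
\newcommand{\Ha}{\mathsf{H}}

\title{Elliptic fibrations with many rational points over global function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The conjectures of Campana and Corvaja--Zannier predict that a non-isotrivial elliptic fibration with a section over projective space acquires the Hilbert property over a finite extension of the ground field. We prove the analogue of this prediction over every global function field of characteristic at least $17$, for a general Weierstrass fibration of any dimension and any degree. This covers properly elliptic surfaces of every geometric genus and elliptic Calabi--Yau varieties of every dimension. The result is unconditional, and wild covers are allowed in the definition of thin sets.
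\end{abstract}

\maketitle

\section{Introduction}

A set of rational points on an integral variety $X$ over a field $K$ is \emph{thin} if, outside a proper closed subset, each of its elements lifts to one of finitely many covers of degree at least two. The variety has the \emph{Hilbert property} if $X(K)$ is not thin \cite[\S3]{Serre}, \cite{FJ}. (A \emph{cover} is a finite surjective generically \'etale morphism of integral varieties. We impose no tameness condition.)

Corvaja and Zannier \cite{CZ} asked whether \'etale covers are the only obstruction to the Hilbert property once rational points are dense. Campana \cite{Campana} expects rational points to be potentially dense on all special varieties. Together, these conjectures say that a simply connected special variety has the Hilbert property over some finite extension; see \cite[Conjecture~1.7]{CDJLZ}. Luger \cite{Luger} extended the question to integral points, settled it for algebraic groups, and showed that the relevant property passes to products.

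For fibrations that are not products much less is known, because one first has to find points on the fibres. We study the basic case over global function fields.

\begin{definition}
Let $K$ be a field of characteristic $p\geq5$ and let $r,\chi\geq1$. A \emph{Weierstrass fibration of height $\chi$} over $\PP^r_K$ is a family of plane cubics
\[
X\colon\quad y^2=x^3+Ax+B,
\]
where $A,B\in K[z_0,\dots,z_r]$ are forms of degrees $4\chi$ and $6\chi$ with $\Delta=4A^3+27B^2\neq0$. We call $X$ a \emph{nodal elliptic surface} if $r=1$ and $\Delta$ has $12\chi$ distinct zeros in $\PP^1(\overline K)$. Such a surface is smooth. It is \emph{ordinary} if Frobenius is bijective on $H^2(X_{\overline K},\cO)$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{Thm:Main}
Let $K$ be a global function field of characteristic $p\geq17$ and let $X\to\PP^r_K$ be a Weierstrass fibration. Assume that the restriction of $X$ to some line in $\PP^r_{\overline K}$ is an ordinary nodal elliptic surface. Then $X$ has the Hilbert property over a finite extension of $K$.
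\end{theorem}

For all $p,r,\chi$, the hypothesis holds on a dense Zariski open set of pairs $(A,B)$ (Remark~\ref{Rem:General}). The canonical sheaf of $X$ is the pullback of $\cO(\chi-r-1)$. So the theorem applies to Calabi--Yau varieties when $\chi=r+1$, and to varieties of Kodaira dimension $\dim X-1$ for all larger $\chi$.

For surfaces and large constant fields, a quadratic twist can replace the field extension. We say that a nodal elliptic surface has \emph{good reduction} at a place $v$ if $A,B$ are $v$-integral and $\Delta$ has $12\chi$ distinct zeros modulo $v$.

\begin{theorem}\label{Thm:Twists}
Let $K_0$ be a global function field of characteristic $p\geq17$ and let $\chi\geq1$. There is a number $q_0$ with the following property. Let $K$ be a constant field extension of $K_0$ with $q\geq q_0$ constants, and let $X$ be an ordinary nodal elliptic surface of height $\chi$ over $K$. Consider the quadratic characters $\psi$ of $K$ that ramify at $2^{12\chi}$ or more places of good reduction of $X$. For all but at most $h^1(X,\Omega^1_{X/K})$ of them, the twist $X^\psi$ has the Hilbert property over $K$.
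\end{theorem}

Earlier proofs of density or of the Hilbert property for elliptic surfaces use a second fibration or multisections of genus at most one \cite{BT,CZ,Demeio,GM,LS}. A surface of Kodaira dimension one has no second elliptic fibration, and a very general complex elliptic surface with $\chi\geq3$ has no rational multisection besides its zero section \cite{UlmerCurves}. Root numbers give points only if one assumes the parity conjecture \cite{CCH,Desjardins}. For a general surface with $\chi$ large, we know of no published proof even of potential density over any global field.

Our points are Heegner points. Write $E_b$ for the fibre of $\pi\colon X\to\PP^1$ over $b$, and put $W=H^1(\PP^1_{\overline K},R^1\pi_*\QQ_2)$.

\begin{theorem}\label{Thm:RankOne}
Let $K_0$ be a global function field of characteristic $p\geq5$ and let $\chi\geq1$. There is a number $q_0$ with the following property. Let $K$ be a constant field extension of $K_0$ with $q\geq q_0$ constants, and let $X$ be a nodal elliptic surface of height $\chi$ over $K$ such that $W(1)$ has no nonzero Galois invariants. Then the set of $b\in\PP^1(K)$ for which $E_b(K)$ has rank one is dense in $\prod_v\PP^1(K_v)$.
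\end{theorem}

If $K_0$ is a rational function field, then $q_0$ depends only on $\chi$ in both theorems.

To prove Theorem~\ref{Thm:RankOne}, we average $L(E_b,T)$ over $b$ and apply Qiu's Gross--Zagier formula \cite{Qiu}. This strategy is classical for quadratic twists \cite{MM}; see \cite{BFKR} for function fields and \cite{HS,HW} for twists by quadratic forms. In our family the conductor is an arbitrarily large power of the number of members, so the approximate functional equation is of no use. We replace it with a vanishing theorem for cohomology in a linear range (Theorem~\ref{Thm:Vanishing}).

The passage from such vanishing to asymptotics over a large fixed finite field is that of \cite{EVW,Sawin,BDPW,MPPR}. The vanishing itself is proved directly in characteristic $p$. We use the weak Lefschetz theorem to give the map $b\colon C\to\PP^1$ many base points, one at a time, and exploit the monodromy of the rational curve that bubbles off at each of them.

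To deduce the Hilbert property, we must show that the generator of $E_b(K)$ escapes any given finite set of twisted isogenies. In degree prime to $p$ we use the ramification of $\psi$, as in \cite{MR}. Twists of Verschiebung have no counterpart in characteristic zero, and there are infinitely many unramified ones. We show that their rational points are tangent to a foliation, which leads to a Frobenius descent. This step builds on the $p$-descent of Voloch \cite{Voloch} and Ulmer \cite{UlmerDescent}. It is the only one that uses ordinarity and $p\geq17$. We prove nothing over number fields.

\begin{con}
In Sections~\ref{Sec:Degenerating}--\ref{Sec:RankOne}, a \emph{sheaf} is a constructible $\QQ_2$-sheaf, and cohomology is taken over $k=\overline{\FF}_q$. Results stated for finite coefficients are applied to $\mathbb Z/2^\nu$ and passed to the limit. The order of $\mathrm{GL}_2(\mathbb Z/2^\nu)$ is prime to $p$, so the $2$-adic cohomology of an elliptic curve is always tame. Closed points of curves are identified with places, and $\kappa(v)$ is the residue field of $v$.
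\end{con}

\section{Degenerating the parameter}\label{Sec:Degenerating}

Until the end of Section~\ref{Sec:RankOne} we work with the following objects:
\begin{itemize}
\item a separating element $t\in K_0$, a constant field extension $K=\FF_q(C)$ of $K_0$ with $C$ smooth projective, and the integral closure $R$ of $\FF_q[t]$ in $K$;
\item a nodal elliptic surface with $A,B\in R[z_0,z_1]$, whose fibre over $(1:0)$ is smooth with $j$-invariant not in $K^p$; we put $s=12\chi$;
\item a finite union $\Sigma$ of fibres of $t$ that contains the poles and ramification points of $t$ and the places of bad reduction; we put $C^\circ=C\setminus\Sigma$;
\item an effective divisor $D$ with support $\Sigma$, so large that $E_{(1:z)}$ is smooth with $dj\neq0$ whenever $z\in k(C)$ vanishes on $D$.
\end{itemize}
Constants implied by $O(1)$ and $\ll$ may depend on all of these. Constants $\mathsf C_1,\mathsf C_2,\dots$ depend only on $K_0$, $t$ and $\chi$.

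Let $n$ be a large multiple of $\deg t$, and let $L=t^*\cO(n/\deg t)$, trivialized away from the poles of $t$. Put $\cV=L\oplus L(-D)$ and $V=H^0(C,\cV)$, and let $\PP$ be the projective space of lines in $V$. Let $U\subseteq\PP$ consist of those $b=(b_0,b_1)$ for which $b_0$ has no zero on $\Sigma$. We allow $b_0$ and $b_1$ to have common zeros.

Let $\cF$ be the first higher direct image of $\QQ_2$ for the family of Weierstrass cubics over $C^\circ\times\mathbb A^2$. Its rank is two where $\Delta\neq0$, zero at the origin, and one elsewhere. It is equivariant under scaling. For $x\in C^\circ(k)$, the induced sheaf $\cF_x$ on $\PP^1$ is a middle extension, pure of weight one. Its geometric monodromy is Zariski dense in $\mathrm{SL}_2$ \cite[3.5.5]{Deligne}. The groups $W_x=H^1(\PP^1,\cF_x)$ form a lisse sheaf on $C^\circ$ with generic stalk $W$. It has rank $s-4$ and is pure of weight two.

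Pulling back $\cF$ along $(x,b)\mapsto(x,b(x))$ and extending by zero over $\Sigma$ gives a sheaf $\cE$ on $C\times\PP$. Its restriction $\cE_b$ to $C\times\{b\}$ has no sections of finite support. For $b\in U$ the curve $E_b$ is not isotrivial, so $\cE_b$ has cohomology only in degree one. Let $\cG$ be the sheaf on $U$ with stalks $H^1(C,\cE_b)$, and let $\cG_j$ be the extension of $\bigwedge^j\cG$ by zero to $\PP$.

Let $\cE_j$ be the tensor product of the $j$ pullbacks of $\cE$ to $C^j\times\PP$. By the K\"unneth formula and the sign rule,
\begin{equation}\label{Eq:Wedge}
\bigl(R\mathrm{pr}_{\PP*}(\cE_j\otimes\cG_0)\bigr)^{S_j}=\cG_j[-j].
\end{equation}

Throughout we put
\[
d=10s,\qquad\kappa=4sd,\qquad\rho=\lfloor n/20d\rfloor,\qquad h_0=\lfloor(n-n/d)/d\rfloor.
\]
We begin with the monodromy of one bubble. The second moment argument below is Katz's \cite{KatzMMP}.

\begin{lemma}\label{Lem:Monodromy}
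Let $x\in C^\circ(k)$, let $k'\supseteq k$ be algebraically closed, and let $y\in k'^2$ satisfy $\Delta_x(y)\neq0$. Let $N$ be the $k'$-variety of vector-valued polynomials $\beta=y\tau^d+\sum_{i<d}\beta_i\tau^i$ such that $\Delta_x(\beta)$ is squarefree. Let $H$ be the lisse sheaf on $N$ with stalks $H_\beta=H^1(\PP^1,\beta^*\cF_x)$. Then $\bigwedge^cH$ has no nonzero coinvariants for $c>s-4$.
\end{lemma}

\begin{proof}
As $y$ varies, the coinvariants are the stalks of a top direct image with compact support. This is constructible, so we may assume $k'=k$. Then all data are defined over a finite field. The sheaf $H$ is pure of weight two, hence geometrically semisimple. It contains the constant sheaf $W_x$ by pullback.

We claim that $H/W_x$ is irreducible. Let $a$ be the trace function of $\cF$ on $\{x\}\times\FF_Q^2$ and let $\bar a$ be its mean. By the trace formula, the trace of Frobenius on $H_\beta/W_x$ is
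\[
-\sum_{\tau\in\FF_Q}\bigl(a(\beta(\tau))-\bar a\bigr)+O(Q^{1/2}).
\]
When the $\beta_i$ range over $\FF_Q^2$, the values $\beta(\tau)$ are uniformly distributed and pairwise independent. The mean of $a^2$ is $Q(1+o(1))$, as $\cF_x$ is irreducible. So the mean square of the trace over $N(\FF_Q)$ is at most $Q^2(1+o(1))$. The claim follows from the orthogonality relations.

Next we find a reflection. Choose coordinates $(l,l')$ on $\mathbb A^2$ such that $l$ divides $\Delta_x$. Let $f$ have a double root at $0$ and otherwise simple roots, and let $g$ be general. Here $f$ and $g$ have degree $d$ and leading coefficients $l(y)$ and $l'(y)$. For $\beta_\epsilon=(f-\epsilon,g)$, the only multiple root of $\Delta_x(\beta_0)$ is the double root at $0$.

Near $l=0$, the sheaf $\cF_x$ is an extension of $\jmath_!\QQ_2$ by $\QQ_2$, where $\jmath$ is the inclusion of $\{l\neq0\}$. So the vanishing cycles at $\epsilon=0$ are the reduced $H^0$ of the two colliding roots. Inertia therefore fixes a hyperplane in $H$ pointwise and acts by $-1$ on the quotient.

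Let $\Gamma$ be the normal subgroup of the monodromy group generated by its reflections. It acts nontrivially on the irreducible quotient $H/W_x$, so $H^\Gamma=W_x$. For a reflection $\sigma$ we have $(\bigwedge^cH)^\sigma=\bigwedge^c(H^\sigma)$. Intersecting over $\sigma$ gives $(\bigwedge^cH)^\Gamma=\bigwedge^cW_x$, which is zero for $c>s-4$. By semisimplicity, the coinvariants vanish too.
\end{proof}

Choose distinct points $x_1,\dots,x_{h_0}\in C^\circ(k)$. For $0\leq h\leq h_0$, put $\cV_h=\cV(-dx_1-\dots-dx_h)$ and $V_h=H^0(C_k,\cV_h)$. Let $\PP_h\subseteq\PP$ be the corresponding linear subspace, of dimension $M_h$. Since $n-dh\geq n/d$, Riemann--Roch shows that
\begin{equation}\label{Eq:Jets}
V_h\longrightarrow H^0(G,\cV_h)\quad\text{is surjective for every effective divisor $G$ with }\deg G\leq10\rho.
\end{equation}
A \emph{jet sheaf of order $c$ at $x$} is a sheaf on $\PP_h$ whose pullback to $V_h\setminus\{0\}$ comes from a sheaf on the jet space $H^0(cx,\cV_h)$.

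At a point $x\in C^\circ(k)$, the form $\Delta$ splits over $\widehat\cO_x$ into $s$ linear forms with distinct reductions. Hence, for $m\leq c$ and jets $\beta\in(\cO_x/\mathfrak m_x^c)^2$,
\begin{equation}\label{Eq:Codim}
\text{the condition }\ord_x\Delta(\beta)\geq m\text{ has codimension at least }\max\bigl(m/s,\min(m,2)\bigr).
\end{equation}

Now fix $h<h_0$ and put $x=x_{h+1}$. Let $\iota$ denote the inclusion $\PP_{h+1}\to\PP_h$, which has codimension $2d$, as well as its base changes. Define
\[
\cN_c=(\iota^!\cE_c)|_{\{(x,\dots,x)\}\times\PP_{h+1}},\qquad\cJ_{c,e}=\mathcal H^{4d+c+e}(\cN_c)^{S_c}\qquad(c\geq0,\ e\in\mathbb Z).
\]

\begin{proposition}\label{Prop:Local}
\begin{enumerate}
\item If $b\in\PP_{h+1}$ and $c>2\ord_x\Delta(b)$, then $(\cJ_{c,e})_b=0$.
\item If $c\leq2\rho$ and $\cJ_{c,e}\neq0$, then $\cJ_{c,e}$ is a jet sheaf of order $c$ at $x$. The codimension $\gamma$ of its support satisfies
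\[
\gamma\geq e,\qquad c\leq\kappa\max(1,\gamma),\qquad c\leq s+\kappa(2\gamma-e).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $b$ be a geometric point of $\PP_{h+1}$ with $m=\ord_x\Delta(b)$ finite, and let $T$ be the strict localization of $\PP_h$ at $b$. Let $\Psi$ be the derived direct image of $\cE$ under $(C\times\PP_h)_{(x,b)}\to T$.

The sheaf $\cE$ is lisse outside a divisor that is finite over $T$. By a theorem of Deligne \cite{Orgogozo}, \cite[1.7]{Illusie}, the complex $\Psi$ is constructible and commutes with base change. So its stalks are nearby cycles over traits, and they lie in degrees $0$ and $1$. Deligne's formula \cite[5.1.1]{Laumon}, applied to the extension by zero of the lisse part of $\cE$, bounds the dimension in degree $1$ by $2m$.

We claim that the stalks vanish in degree $0$. Fix a trait $T'\to T$ centred at $b$. If $(b_0,b_1)$ has a zero on the Milnor fibre, then every section of $\cE$ on that fibre vanishes at this zero. It then vanishes everywhere, because the fibre is connected and $\cE$ has no sections of finite support.

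Otherwise $(b_0,b_1)$ is a regular sequence on $(C\times T')_{(x,b)}$. The exceptional curve of its blow-up is identified with the $\PP^1$ carrying $\cF_x$. A nonzero section, defined after a finite extension of $T'$, would give a nonzero vector fixed by an open subgroup of the monodromy group of $\cF_x$. This is impossible, and the claim follows.

Thus $\Psi=\Phi[-1]$ for a sheaf $\Phi$ with stalks of dimension at most $2m$. The K\"unneth formula for nearby cycles over a general base \cite[Theorem~2.3]{Illusie} identifies the stalk of $\cN_c$ at $b$ with $R\Gamma_{\PP_{h+1}}(T,\Psi^{\otimes c})$. Hence
\begin{equation}\label{Eq:Stalk}
(\cJ_{c,e})_b=H^{4d+e}_{\PP_{h+1}}\bigl(T,{\textstyle\bigwedge^c}\Phi\bigr),
\end{equation}
which proves (1).

For (2), consider the vector bundle on $C^c$ with fibre $H^0(y_1+\dots+y_c+dx,\cV_h)$ over $(y_1,\dots,y_c)$. The map from $C^c\times V_h$ to this bundle is smooth by \eqref{Eq:Jets}. Both $\cE_c$ and the subspace $C^c\times V_{h+1}$ are pulled back along it. By smooth base change, $\cJ_{c,e}$ is a jet sheaf of order $c$.

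The sheaf $\cE_c$ lies in ${}^pD^{\leq M_h+c}$. The functor $\iota^!$ raises perverse degrees by at most $2d$, and restriction does not raise them. So $\cN_c\in{}^pD^{\leq M_{h+1}+4d+c}$, which gives $\gamma\geq e$.

By (1) and \eqref{Eq:Codim} we have $\gamma\geq(c/2-sd)/s$, so $c\leq\kappa\max(1,\gamma)$. The last inequality in (2) follows from these two, unless $\gamma=e=0$.

So assume that $\cJ_{c,0}$ is nonzero at the geometric generic point $\xi\in V_{h+1}(k')$. We must show that $c\leq s$. At $\xi$, the scheme $T$ is regular of dimension $2d$, and \eqref{Eq:Stalk} is cohomology with support in the closed point. By local duality it is dual to $\Hom(\bigwedge^c\Phi,\QQ_2)$. So the generic stalk of $\bigwedge^c\Phi$ carries a nonzero Galois-invariant linear form.

Let $u$ be a uniformizer at $x$ and write $\xi=yu^d+\cdots$, so that $\Delta_x(y)\neq0$. Choose linear maps $\nu_i\colon k^2\to V_h$ with $\nu_i(a)\equiv au^i\bmod u^d$ for $0\leq i<d$. With indeterminate vectors $\beta_i$, the formula
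\[
b=\xi+\sum_{i<d}\lambda^{d-i}\nu_i(\beta_i)
\]
defines a dominant map from the trait $\Spec k'(\beta)[[\lambda]]$ to $T$.

Blow up the point $u=\lambda=0$ on the product of $C$ with this trait, and put $\tau=u/\lambda$. The map $b$ to $\PP^1$ extends along the exceptional curve, where it equals $\beta=y\tau^d+\sum\beta_i\tau^i$. As $\beta$ is transversal to $\Delta=0$ and the ramification is tame, the only vanishing cycles on this curve are at the node $\tau=\infty$. We obtain an exact sequence of Galois modules
\[
0\longrightarrow H_\beta\longrightarrow\Phi_{\overline\eta}\longrightarrow(\cF_x)_y(-1),
\]
whose last term is trivial of dimension two. So one of $\bigwedge^cH$, $\bigwedge^{c-1}H$, $\bigwedge^{c-2}H$ has nonzero coinvariants. By Lemma~\ref{Lem:Monodromy}, $c\leq s-2$.
\end{proof}

\section{A vanishing theorem}\label{Sec:Vanishing}

The goal of this section is the following statement, with $\varepsilon=1/(60d\kappa)$.

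\begin{theorem}\label{Thm:Vanishing}
If $n$ is large, $j\geq n/2$ and $i\leq\varepsilon n$, then $H^{2M_0-i}(\PP,\cG_j)=0$.
\end{theorem}

We will move a nonzero class from $\PP_h$ to $\PP_{h+1}$. For this we need the degeneration at $x_{h+1}$ to be independent of all others, outside a set of large codimension.

Fix a divisor $D'$ supported on $\Sigma$ such that the coefficients of $\Delta$, as sections of $\cO(D')$, are regular and vanish on $\Sigma$. For $b\in V_h$ with $\Delta(b)\neq0$, regard $\Delta(b)$ as a section of $L^s(D')$ and put
\[
Z_h(b)=\operatorname{div}\Delta(b)-(sd-1)(x_1+\dots+x_h).
\]
This is an effective divisor of degree $s(n-dh)+h+O(1)$. It contains $\Sigma_h=\Sigma\cup\{x_1,\dots,x_h\}$, and $\cE_b$ is lisse outside it. It is the zero divisor of $\Delta_h(b)$, for a polynomial map $\Delta_h$ from $\cV_h$ to a line bundle. Let $\mu_h(b)$ be the sum of the multiplicities of the multiple points of $Z_h(b)$.

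Suppose that for each $a\leq h$ we are given a jet sheaf $\cJ_a$ of order $c_a\leq2\rho$ at $x_a$. Suppose also that its non-lisse locus $Y_a$ in the jet space has codimension at least $c_a/\kappa$. We call such a collection \emph{admissible} and put $\cJ=\cG_0\otimes\bigotimes_a\cJ_a$. We call $b\in\PP_h$ \emph{good} if
\[
\Delta(b)\neq0,\qquad\mu_h(b)\leq\rho,\qquad\sum_{a\,:\,b\in Y_a}c_a\leq\rho.
\]

\begin{lemma}\label{Lem:Good}
The points that are not good lie in a closed subset of $\PP_h$ of codimension at least $\rho/\kappa-O(1)=3\varepsilon n-O(1)$.
\end{lemma}

\begin{proof}
Suppose the third condition fails. Then $b\in Y_a$ for all $a$ in some set $I$ with $\rho<\sum_Ic_a\leq3\rho$. By \eqref{Eq:Jets} these conditions are independent, so their codimension is at least $\rho/\kappa$.

Suppose one of the first two conditions fails. Then $\Delta_h(b)$ vanishes on a divisor $\sum m_yy$ of degree $\rho$ or $\rho+1$ with all $m_y\geq2$. The conditions at the different points $y$ are again independent.

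For $y\notin\Sigma_h$, we subtract one from the bound \eqref{Eq:Codim} to allow for the choice of $y$. This leaves at least $\max(1,m_y/s-1)\geq m_y/2s$. For $y=x_a$ the codimension is at least $(m_y-1)/s\geq m_y/2s$. For each of the finitely many $y\in\Sigma$, factoring $\Delta$ over an algebraic closure of the local field gives at least $m_y/s-O(1)$. The total is at least $\rho/2s-O(1)$.
\end{proof}

\begin{lemma}\label{Lem:Product}
Let $h<h_0$, $x=x_{h+1}$ and $0\leq c\leq j$. Write $\cE_j=\cE_c\otimes\cE_{j-c}$, using the first $c$ and the last $j-c$ coordinates. The natural map
\[
\iota^!\cE_c\otimes\iota^*(\cE_{j-c}\otimes\cJ)\longrightarrow\iota^!(\cE_j\otimes\cJ)
\]
is an isomorphism at every point $(x,\dots,x,y_{c+1},\dots,y_j,b)$ such that all $y_i\neq x$ and $b\in\PP_{h+1}$ is a good point of $\PP_h$.
\end{lemma}

\begin{proof}
We may work on $V_h$ and discard the factors that are lisse at the given point. We may then use $\mathbb Z/2^\nu$-coefficients.

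We use the following descent statement. Let $T'\to T$ be the map of strict localizations induced by a smooth morphism. Suppose that a sheaf on $T'$ is lisse, with monodromy of order prime to $p$, on the preimage of each member of a stratification of $T$. Then it is a pullback from $T$. Indeed, smooth morphisms are locally acyclic and locally $1$-aspherical away from $p$ \cite[XV, 2.1]{SGA4}. By the second property, the restriction of the sheaf to each stratum descends. By the first, pullback is fully faithful on derived categories, so its essential image is closed under extensions.

Let $P_1^0$ be the part of $Z_h(b)$ at $x$, and let $P_2^0$ be its part at the other multiple points. Put $G_1=dx$ and $G_2=\Sigma+\sum_{b\in Y_a}c_ax_a$. For $i=1,2$ define
\[
J_i=\bigl\{(P,\beta):P\in\Sym^{\deg P_i^0}C,\ \beta\in H^0(P+G_i,\cV_h),\ \Delta_h(\beta)|_P=0\bigr\}.
\]
Let $\widetilde V$ be the scheme of triples $(b',P_1,P_2)$ such that $\Delta_h(b')$ vanishes on $P_1$ and on $P_2$. At $(b,P_1^0,P_2^0)$, the map $\widetilde V\to V_h$ is \'etale by Hensel's lemma. The map $\widetilde V\to J_1\times J_2$ is smooth there, since by \eqref{Eq:Jets} it is a base change of a surjection of vector bundles.

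Near a point of $P_i^0$, the loci on which $\cE$ has rank $0$, $1$ and $2$ are pulled back from $C\times J_i$. So $\cE$ is \'etale locally a pullback from $C\times J_i$. Near a simple point of $Z_h(b)$, it is likewise a pullback from $\mathbb A^1$ along a local equation of $Z_h$, and this equation is \'etale in the direction of $C$. Finally, the subspace $V_{h+1}$ is pulled back from $J_1$, and the remaining factors of $\cJ$ are pulled back from $J_2$.

\'Etale locally we have thus found a smooth map to a product
\[
(C^c\times J_1)\times(C^{c'}\times J_2\times\mathbb A^{c''}).
\]
The immersion $\iota$ and the sheaf $\cE_c$ come from the first factor, while $\cE_{j-c}\otimes\cJ$ comes from the second. The lemma follows from smooth base change and the K\"unneth formula for $\iota^!$ on a product over a field.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Vanishing}]
Assume that the group is nonzero. By induction on $h\leq h_0$ we construct nonzero sheaves $\cJ_a=\cJ_{c_a,e_a}$ at $x_a$, for $a\leq h$, with $c_a\leq2\rho$. Let $\gamma_a$ be the codimension of the support of $\cJ_a$, and put $i_h=i+\sum_{a\leq h}e_a$ and $j_h=j-\sum_{a\leq h}c_a$. We require that
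\begin{equation}\label{Eq:Induction}
H^{2M_h-i_h}(\PP_h,\cG_{j_h}\otimes\cJ)\neq0\qquad\text{and}\qquad\sum_{a\leq h}(2\gamma_a-e_a)\leq i.
\end{equation}
By Proposition~\ref{Prop:Local}, such a collection is admissible. Moreover $\sum\gamma_a\leq i$ and $i_h\leq2i$, because $\gamma_a\geq e_a$.

Suppose that \eqref{Eq:Induction} holds for some $h<h_0$. Put $m=2M_h-i_h$, $x=x_{h+1}$ and $\mathcal A=\cG_{j_h}\otimes\cJ$. The complement of $\PP_{h+1}$ in $\PP_h$ is covered by $2d$ affine opens, and $m\geq M_h+2d$. By Artin vanishing it has no cohomology in degree $m$. Hence $H^m(\PP_{h+1},\iota^!\mathcal A)\neq0$.

Let $Z\subseteq\PP_{h+1}$ be the intersection with the closed set of Lemma~\ref{Lem:Good}, and let $O$ be its complement in $\PP_{h+1}$. The codimension of $Z$ exceeds $2i+1$. Since $\iota^!\mathcal A\in{}^pD^{\leq M_h+2d}$, its restriction to $Z$ has no cohomology above degree $M_h+2d+\dim Z$, and this number is less than $m$. So $H^m_c(O,\iota^!\mathcal A)\neq0$. By \eqref{Eq:Wedge}, this means that
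\[
H_c^{m+j_h}\bigl(C^{j_h}\times O,\iota^!(\cE_{j_h}\otimes\cJ)\bigr)^{S_{j_h}}\neq0.
\]

Stratify $C^{j_h}$ by the number $c$ of coordinates equal to $x$. By Lemma~\ref{Lem:Product}, there is a $c$ with
\[
H_c^{m+j_h}\bigl((C\setminus\{x\})^{j_h-c}\times O,\ \cN_c\otimes\cE_{j_h-c}\otimes\cJ\bigr)^{S_c\times S_{j_h-c}}\neq0.
\]
The sheaf $\cE$ vanishes on $\{x\}\times\PP_{h+1}$, so we may replace $C\setminus\{x\}$ by $C$ and apply \eqref{Eq:Wedge} again. Filtering $\cN_c$ by its cohomology sheaves, we find an $e$ such that
\begin{equation}\label{Eq:Step}
H_c^{2M_{h+1}-i_h-e}(O,\cG_{j_h-c}\otimes\cJ\otimes\cJ_{c,e})\neq0.
\end{equation}
On $O$ we have $\ord_x\Delta(b)\leq\rho$, so $c\leq2\rho$ by Proposition~\ref{Prop:Local}(1). Put $\cJ_{h+1}=\cJ_{c,e}$.

The sheaves $\cJ_a$ with $a\leq h+1$ and $\gamma_a>0$ have total order at most $\kappa i+2\rho\leq10\rho$. By \eqref{Eq:Jets}, the sheaf in \eqref{Eq:Step} is therefore supported in codimension at least $\sum_{a\leq h+1}\gamma_a$. Nonvanishing forces $2\sum\gamma_a\leq i_{h+1}$, which is the inequality in \eqref{Eq:Induction}. In particular $i_{h+1}\leq2i$. So replacing $O$ by $\PP_{h+1}$ does not change the group \eqref{Eq:Step}, and the induction is complete.

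For $h=h_0$, Proposition~\ref{Prop:Local}(2) gives
\[
j_{h_0}\geq n/2-sh_0-\kappa i\geq n/2-n/10-n/100.
\]
On the other hand, the Grothendieck--Ogg--Shafarevich formula bounds the dimension of the stalks of $\cG$ on $U\cap\PP_{h_0}$ by
\[
2\deg Z_{h_0}+O(1)\leq2(s+1)n/d+O(1)\leq n/4.
\]
So $\cG_{j_{h_0}}$ vanishes on $\PP_{h_0}$, contradicting \eqref{Eq:Induction}.
\end{proof}

\section{Fibres of rank one}\label{Sec:RankOne}

For $b\in U(\FF_q)$, put
\[
L_b(T)=\det(1-T\,\Frob\mid\cG_b)=\prod_{v\in C^\circ}\det(1-T^{\deg v}\Frob_v\mid\cF_{v,b(v)})^{-1}=\sum_ja_j(b)T^j.
\]
This is $L(E_b,T)$ with the Euler factors at $\Sigma$ and at the common zeros of $b_0,b_1$ removed. Its degree is at most $3sn$, and its inverse roots have absolute value at most $q$. We write $\mathbf E_n$ for the average over $U(\FF_q)$.

\subsection{The first moment}

We first bound the high coefficients. As in \cite{Sawin}, the number of Frobenius eigenvalues is controlled by Katz's bound \cite[Theorem~12]{KatzBetti}: a subscheme of $\mathbb A^N$ cut out by $N'$ equations of degree at most $\delta$ has total compactly supported Betti number at most $3(\delta+2)^{N+N'}$.

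\begin{lemma}\label{Lem:High}
For $n$ large and $j\geq n/2$, we have $\mathbf E_n(a_j)\ll\mathsf C_1^nq^{j-\varepsilon n/2}$.
\end{lemma}

\begin{proof}
We may assume $j\leq3sn$. Let $\widetilde U\subseteq V$ be the cone over $U$. For $Q=q^\nu$, let $S(Q)$ be the sum of $a_j(b)$ over $\widetilde U(\FF_Q)$, with $L_b$ formed over $\FF_Q$. By Theorem~\ref{Thm:Vanishing} and \cite{Deligne}, we have $S(q^\nu)=\sum\pm\alpha^\nu$ with all $|\alpha|\leq q^{j+M_0+1-\varepsilon n/2}$. After cancellation, such an expression is unique. Since $\#\widetilde U(\FF_q)\gg q^{M_0+1}$, it suffices to find some expression of this shape with at most $\mathsf C_1^n$ terms.

Write $C^\circ=\Spec R[1/\sigma]$ with $\sigma\in\FF_q[t]$, and fix a basis of $R$ over $\FF_q[t]$ inside $K_0$. Group the Euler factors by the monic irreducible $P\in\FF_Q[t]$, $P\nmid\sigma$, lying below them. The inverse of the factor at $P$ is a polynomial of degree at most $2\deg t$ in $T^{\deg P}$. It is the numerator of the zeta function of the Weierstrass cubic over $R\otimes_{\FF_q[t]}\kappa(P)$. Its coefficients are therefore integer polynomials in point counts of bounded symmetric powers of this cubic, of its base, and of the affine line over its base. After stratifying, we can write the inverse factor as
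\[
1-\sum_\lambda\epsilon_\lambda N_\lambda(P,b)T^{d_\lambda\deg P},\qquad\epsilon_\lambda=\pm1,\quad d_\lambda\geq1.
\]
Here $\lambda$ runs over a finite alphabet, and $N_\lambda(P,b)$ counts the solutions modulo $P$ of a fixed polynomial system. The parameters of the system are $t$ and the coordinates of $A(b),B(b)\in R$. These data depend only on $K_0$ and $t$. For $K_0=\FF_p(t)$ they can be chosen over $\mathbb Z$.

Expand each Euler factor as a sum over words in this alphabet. For a term of the product, let $m_{i,\lambda}$ be the product of those $P$ whose word has $i$th letter $\lambda$, and put $m_i=\prod_\lambda m_{i,\lambda}$. The terms of degree $j$ correspond to the arrays of monic polynomials such that
\[
m_1\text{ is squarefree and prime to }\sigma,\qquad m_{i+1}\mid m_i,\qquad\sum d_\lambda\deg m_{i,\lambda}=j.
\]
There are at most $\mathsf C_2^n$ choices for the degrees. Fix one, and form an affine scheme $Y$ whose unknowns are the coefficients of:
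\begin{itemize}
\item $b$, an inverse of $b_0$ on $\Sigma$, the $m_{i,\lambda}$, and an inverse of $\sigma\,dm_1/dt$ modulo $m_1$;
\item the remainders $A_i,B_i$ of $A_{i-1},B_{i-1}$ modulo $m_i$, where $A_0=A(b)$ and $B_0=B(b)$;
\item a solution of the system $\lambda$ modulo $m_{i,\lambda}$, with parameters $A_i,B_i$;
\item the quotients in all these divisibilities and congruences.
\end{itemize}
Since $\sum\deg m_i\leq j$, there are at most $\mathsf C_3n$ unknowns and equations, and the equations have degree at most $\mathsf C_3$. The contribution to $S(Q)$ is the sum over $Y(\FF_Q)$ of the product of the M\"obius values $\mu(m_{i,\lambda})$ with $\epsilon_\lambda=-1$.

Up to a fixed sign, this product is the trace function of the lowest nonzero sheaf $R^af_!\QQ_2$, where $f\colon Y'\to Y$ is the product of the tori of units modulo those $m_{i,\lambda}$. The squaring map on the tori acts on the different sheaves $R^af_!\QQ_2$ by different scalars, so the Leray spectral sequence degenerates. The number of eigenvalues that occur is thus at most the total Betti number of $Y'$. This scheme has a presentation of the same kind as $Y$, so Katz's bound finishes the proof.
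\end{proof}

Next we study the expected main term
\[
Z(T)=\prod_{v\in C^\circ}Z_v(T),\qquad Z_v(T)=\frac1{\#\kappa(v)^2}\sum_{y\in\kappa(v)^2}\det(1-T^{\deg v}\Frob_v\mid\cF_{v,y})^{-1}.
\]

\begin{proposition}\label{Prop:Moment}
The series $Z$ is holomorphic on $|T|<q^{-7/8}$. If $W(1)$ has no nonzero Galois invariants, then $Z(1/q)\neq0$. If $q\geq\mathsf C_4$, then as $n\to\infty$,
\[
\mathbf E_n\bigl(L_b(1/q)\bigr)\longrightarrow Z(1/q)\qquad\text{and}\qquad\mathbf E_n\bigl(L_b'(1/q)\bigr)\longrightarrow Z'(1/q).
\]
\end{proposition}

\begin{proof}
Put $Q=\#\kappa(v)$ and $\tau=T^{\deg v}$. The coefficient of $\tau$ in $Z_v$ is $-(Q-1)Q^{-2}\tr(\Frob_v\mid W)$. The coefficient of $\tau^2$ is $O(Q^{1/2})$ by \cite{Deligne}, since $\Sym^2\cF_v$ has no geometric coinvariants. The coefficient of $\tau^a$ is at most $(a+1)Q^{a/2}$ in absolute value. Hence, for $|T|\leq q^{-7/8}$,
\[
Z_v(T)=\det(1-Q^{-1}\tau\,\Frob_v\mid W)\bigl(1+O(Q^{-9/8})\bigr).
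\]
The product of the error factors converges absolutely. It is nonzero at $1/q$, because $Z_v(1/q)>0$. The product of the determinants is
\[
\det\bigl(1-q^{-1}T\,\Frob\mid H^2_c(C^\circ,W)\bigr)\big/\det\bigl(1-q^{-1}T\,\Frob\mid H^1_c(C^\circ,W)\bigr).
\]
The denominator has no zero with $|T|<q^{-1/2}$. As $W$ is geometrically semisimple, the numerator vanishes at $1/q$ only if $W(1)$ has nonzero invariants. This proves the first two claims.

For $j\leq n/2$, the number $a_j(b)$ is a sum over the effective divisors of degree $j$ on $C^\circ$. The term of a divisor depends only on the values of $b$ on its support. By Riemann--Roch, these values are uniformly distributed and independent, also of the values on $\Sigma$. So $\mathbf E_n(a_j)$ is the $j$th coefficient of $Z$. If $q^{\varepsilon/2}>\mathsf C_1$, then Lemma~\ref{Lem:High} shows that the remaining coefficients contribute $o(1)$ to both averages.
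\end{proof}

\subsection{Proof of Theorem~\ref{Thm:RankOne}}

Let a nonempty open subset of $\prod_v\PP^1(K_v)$ be given. The $j$-map has simple poles, so it is separable. By weak approximation, the open set contains a $K$-point whose fibre is smooth with $dj\neq0$. Move this point to $(1:0)$ and rescale $A,B$ to have coefficients in $R$. Choose $\Sigma$ and $D$ so large that every $b\in U(\FF_q)$ lies in the open set.

By \cite{Qiu}, an elliptic curve of analytic rank one over a global function field has rank one. Assume for a contradiction that no $L(E_b,T)$ with $b\in U(\FF_q)$ has a simple zero at $1/q$, for any $n$.

Let $e(b)$ be the degree of the divisor of common zeros of $b_0$ and $b_1$. The minimal discriminant of $E_b$ has degree $12\chi(n-e(b))+O(1)$. Since $dj\neq0$, Szpiro's inequality \cite{PS} shows that the polynomial $L(E_b,T)$ has degree $N_b\geq2(n-e(b))-O(1)$.

If $L(E_b,1/q)\neq0$, then this value is positive by the Riemann hypothesis, and the functional equation gives $TL'/L=N_b/2$ at $T=1/q$. Removing the Euler factor at $v$ preserves positivity and changes $TL'/L$ by at most $2\deg v$. If $L(E_b,1/q)=0$, then by assumption the derivative vanishes as well. In both cases, for $n$ large,
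\[
L_b(1/q)\geq0,\qquad\text{and}\qquad q^{-1}L_b'(1/q)\geq\tfrac n2L_b(1/q)\quad\text{if }e(b)\leq n/10.
\]

The proportion of $b$ with $e(b)=e$ is $\ll q^eq^{-2e}$. Moreover $|L_b(1/q)|$ and $q^{-1}|L_b'(1/q)|$ are at most $\mathsf C_5^n$. So if $q>\mathsf C_5^{10}$, the $b$ with $e(b)>n/10$ contribute an exponentially small amount. Therefore
\[
q^{-1}\mathbf E_n\bigl(L_b'(1/q)\bigr)\geq\tfrac n2\,\mathbf E_n\bigl(L_b(1/q)\bigr)-o(1).
\]
By Proposition~\ref{Prop:Moment}, the left side is bounded and the right side tends to infinity. This contradiction proves the theorem.\qed

\section{The Hilbert property}\label{Sec:HP}

In this section $p\geq17$, the surface $X$ is ordinary and nodal over $K=\FF_q(C)$, and $q$ is large. The quadratic character $\psi$ ramifies at a set $\Theta$ of $2^{12\chi}$ places of good reduction of $X$. We write $E$ for the generic fibre of $X^\psi$, an elliptic curve over $F=K(z)$. From now on $A,B,\Delta$ and $E_b$ refer to $X^\psi$.

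Put $\cP=\prod_v\PP^1(K_v)$. A subset of $\PP^1(K)$ is \emph{negligible} if it is nowhere dense in $\cP$. A set is negligible if it misses a nonempty open subset of $\PP^1(K_v)$ for infinitely many $v$. Thin sets are negligible: the proof of \cite[Theorem~3.5.3]{Serre} applies to generically \'etale covers over any global field.

Let $w$ be a closed point of $\PP^1_K$, with closure $\overline w$ in $S=C\times\PP^1$. By Chebotarev's theorem, $\overline w$ has a $\kappa(v)$-rational point above $v$ for infinitely many $v$. A \emph{test arc at $w$} is a point $b\in\PP^1(\cO_v)$ that meets $\overline w$ transversally at such a point. We always discard finitely many $v$ as needed. The slope of a test arc can be prescribed in $\kappa(v)$, with at most one exception, and this is an open condition on $b$.

\subsection{Coverings of degree prime to $p$}

Let $\ell\neq p$ be a prime. The module $E[\ell]$ is irreducible over $\overline K(z)$. Indeed, an isogeny of degree $\ell$ would turn every fibre of type $I_1$ into one of type $I_\ell$, whereas it preserves the degree of the discriminant.

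\begin{proposition}\label{Prop:Tame}
There is a nonempty open set $\cP_0\subseteq\cP$ with the following property. For every prime $\ell\neq p$ and every nonzero $\xi\in H^1(F,E[\ell])$, the set of $b\in\PP^1(K)\cap\cP_0$ such that $\xi_b$ comes from $E_b(K)$ is negligible.
\end{proposition}

\begin{proof}
Suppose that $\xi$ is nonzero on the inertia group at some $w$. The extension of $F$ that splits $E[\ell]$ and $\xi$ is tame at $w$. By Abhyankar's lemma, $\xi_b$ is nonzero on inertia for every test arc $b$ at $w$. But $E_b$ has good reduction or type $I_1$, so its points over the maximal unramified extension form an $\ell$-divisible group. Hence $\xi_b$ does not come from a local point, and the set in question is negligible.

The remaining classes are the Galois invariants in $H^1(\PP^1_{\overline K},\jmath_*E[\ell])$, where $\jmath$ is the inclusion of the generic point. This group has dimension $12\chi-4$. It is the twist by $\psi$ of the corresponding group for $X$, which is unramified at $\Theta$ by tameness. For odd $\ell$, an element of inertia at a place of $\Theta$ therefore acts by $-1$, so there are no nonzero invariants.

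For $\ell=2$, assign distinct places $v_\xi\in\Theta$ to the nonzero invariant classes $\xi$. We may regard $\xi$ as a class for $X$. It extends over $\cO_{v_\xi}$ and remains nonzero on the geometric special fibre. There it defines a cover of $\PP^1$ of degree four. Its geometric monodromy group surjects onto $\mathrm{GL}_2(\FF_2)$ and has no fixed point, so it is $S_4$.

The genus of this cover is bounded in terms of $\chi$. As $q$ is large, there is a point $\bar b\in\PP^1(\kappa(v_\xi))$ outside $\Delta=0$ with no rational preimage. If $b$ reduces to $\bar b$, then $\xi_b$ is unramified and nonzero at $v_\xi$. The Kummer image of a ramified quadratic twist of a curve with good reduction contains no such class \cite[Lemma~2.11]{MR}. We let $\cP_0$ be defined by these congruences.
\end{proof}

\subsection{Twists of Verschiebung}

Let $\Sel_p$ be the $p$-Selmer group of $E$ over $\overline K(z)$. The Mordell--Weil group is a quotient of $\mathrm{Pic}(X_{\overline K})$, and the Tate--Shafarevich group is $\mathrm{Br}(X_{\overline K})$. So $\dim\Sel_p\leq\dim H^2(X_{\overline K},\mu_p)$.

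Frobenius is bijective on all $H^i(X_{\overline K},\cO)$. Thus the sheaf of exact $1$-forms is acyclic, and by duality so is the sheaf of exact $2$-forms. Hence \cite[Proposition~7.3]{BK} applies, and it gives $\dim H^2(X_{\overline K},\mu_p)=h^1(X,\Omega^1_{X/K})$.

The Galois module $\Sel_p$ is the twist by $\psi$ of a fixed module. After excluding at most $h^1(X,\Omega^1_{X/K})$ characters, we may therefore assume that
\begin{equation}\label{Eq:Selmer}
\Sel_p\text{ has no nonzero Galois invariants.}
\end{equation}

Write $[p]=\Ver\circ\Fr$, with $\Fr\colon E\to E^{(p)}$ and $\Ver\colon E^{(p)}\to E$. Let $\Ha$ be the Hasse invariant and let $\mathcal C$ be the Cartier operator. All differentials below are taken over $\FF_p$. We recall two standard facts; see \cite{AM,UlmerDescent,Voloch}.

\begin{enumerate}
\item[(a)] For an elliptic scheme with trivialized Hodge bundle, $\ker\Ver$ is the kernel of $\wp(u)=u^p-\Ha u$ on $\mathbb G_a$. So over a local ring or a field, its torsors are classified by the cokernel of $\wp$. At a place of good or multiplicative reduction, the classes of local points lie in the image of $\cO_v$. In the multiplicative case this holds because $\Ver$ is surjective on the points of a Tate curve.
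\item[(b)] The curve $E^{(p)}$ has an equation whose coefficients are $p$th powers. So $\omega_0=dx/y$ is a regular closed absolute $1$-form on it, and $\mathcal C\omega_0=\Ha\omega_0$. The map $P\mapsto P^*\omega_0$ on points over a field is additive, and its kernel is the image of $\Fr$. The form $P^*\omega_0$ is regular at a place of good reduction. By Tate's parametrization, it has at most a simple pole at a multiplicative place.
\end{enumerate}

\begin{proposition}\label{Prop:Wild}
Assume \eqref{Eq:Selmer}. Let $Y\to E$ be the twist of $\Ver$ by a class $\xi\in H^1(F,\ker\Ver)$. Then the set $\mathcal B$ of $b\in\PP^1(K)$ for which the image of $Y_b(K)$ is not contained in $pE_b(K)$ is negligible.
\end{proposition}

\begin{proof}
Assume that $\mathcal B$ is dense in a nonempty open set $\cP'\subseteq\cP$.

\emph{Step 1: $Y$ has a point $Q_w$ over the strict henselization of $F$ at every $w$.} Trivialize the Hodge bundle at $w$, and represent $\xi$ by an $f\in F$ whose pole order $m\geq0$ at $w$ is minimal.

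If $m=0$ and $E$ has good reduction at $w$, then $Y$ extends to a torsor under an elliptic scheme. If $m=0$ and $E$ has multiplicative reduction, then $\Ha$ is a unit and $\xi$ is unramified. In both cases the point $Q_w$ exists.

Suppose that $m>0$. We find test arcs $b$ at $w$ with $f(b)\notin\cO_v+\wp(K_v)$. By (a), this makes $\mathcal B$ negligible, a contradiction. If $p\nmid m$, then every test arc works.

If $p\mid m$, write $f=a\varpi^{-m}$, where $\varpi$ is a local equation of $\overline w$. By minimality, $a$ is not a $p$th power in $\kappa(w)$, so $da$ is nonzero at almost all points of $\overline w$. Choose the slope so that $b^*da$ does not vanish at $v$. Then $d(f(b))$ has a pole of order $m$. But if $f(b)\in\cO_v+\wp(u)$, then this pole has order at most $m/p+1<m$.

\emph{Step 2: the rational points are horizontal for a connection.} A \emph{connection} is a regular absolute $1$-form $\omega$ on $Y$ that induces the invariant relative differential given by $\omega_0$. Over $F^{\mathrm{sep}}$, connections exist and form an affine space under $\Omega_{F^{\mathrm{sep}}}$. So they exist over $F$. For points $Q$ of $Y$ and $P$ of $E^{(p)}$, we have
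\begin{equation}\label{Eq:Additive}
(Q+P)^*\omega=Q^*\omega+P^*\omega_0.
\end{equation}

Globally, $\omega_0$ takes values in $\cO(-p\chi)$. Put
\[
\Omega=\Omega_S|_{\PP^1_K}\cong\cO\oplus\cO(-2),\qquad\cM=\Omega(-p\chi)\otimes\cO(\operatorname{div}\Delta)\cong\Omega\bigl((12-p)\chi\bigr).
\]
Call $\omega$ \emph{regular at $w$} if $Q_w^*\omega$ is a regular section of $\cM$ at $w$. By (b) and \eqref{Eq:Additive}, this does not depend on the choice of $Q_w$. The regular connections form an \'etale torsor under $\cM$, with a class in $H^1(\PP^1_K,\cM)$.

Now $H^1(\PP^1_K,\Omega(-1))$ has dimension $2$, while the forms of degree $(p-12)\chi-1$ span a space of dimension at least $5$. So some nonzero form $\tau$ of this degree kills the class. In other words, there is a connection $\omega$ such that $\tau\,Q_w^*\omega$ is a regular section of $\Omega(-1)$ at every $w$.

Spread the points $Q_w$ out to finitely many \'etale neighbourhoods that cover $C'\times\PP^1$, where $C'\subseteq C$ is a dense open set. Let $Q\in Y_b(K)$. By (b) and \eqref{Eq:Additive}, the form $\tau(b)Q^*\omega$ is a section of $\Omega_C\otimes b^*\cO(-1)$ that is regular on $C'$.

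Shrink $\cP'$ so that, at each $v\notin C'$, it confines $b$ to a compact disc over which $Y$ is smooth and proper and $\omega$ has no pole. By compactness, the poles of $\tau(b)Q^*\omega$ at these places are bounded. Hence this form is zero once the degree of $b$ is large. After removing finitely many elements from $\mathcal B$, we obtain
\begin{equation}\label{Eq:Horizontal}
Q^*\omega=0\qquad\text{for all }b\in\mathcal B\cap\cP'\text{ and }Q\in Y_b(K).
\end{equation}

It follows that $\omega$ is regular at every $w$. Otherwise $Q_w^*\omega$ has an excess pole, which persists on the test arcs at $w$ for all but one slope. By (b) and \eqref{Eq:Additive}, no point over such an arc satisfies \eqref{Eq:Horizontal}.

\emph{Step 3: $d\omega=0$ and $\mathcal C\omega=\Ha\omega$.} Trivialize $Y$ over a finite separable extension $F'$ of $F$, so that $\omega=\omega_0+\eta$ with $\eta\in\Omega_{F'}$. By \eqref{Eq:Horizontal}, for $b\in\mathcal B\cap\cP'$ we have $b^*\eta=-P^*\omega_0$ for some point $P$ over $K^{\mathrm{sep}}$. So
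\begin{equation}\label{Eq:Cartier}
\mathcal C(b^*\eta)=\Ha(b)\,b^*\eta.
\end{equation}
Fix a place $v$ with uniformizer $u$. On a small disc in the projection of $\cP'$ to $K_v$, we can write $\eta=\eta_1du+\eta_2dz$. Here $\eta_1,\eta_2$ are power series in $z$ over a finite separable extension of $K_v$. By continuity, \eqref{Eq:Cartier} holds for all $b$ in this disc.

Write $d\eta=\phi\,dz\wedge du$. Replacing $b$ by $b+g$ changes $b^*\eta$ by
\[
d\bigl(g\eta_2(b)\bigr)+g\phi(b)\,du+O(g^2).
\]
Suppose that $\phi(b)\neq0$. Choose $g_0\in\{1,u,\dots,u^{p-1}\}$ with $\mathcal C(g_0\phi(b)du)\neq0$, and take $g=g_0u^{pN}$. The left side of \eqref{Eq:Cartier} changes by a form of valuation $N+O(1)$. The right side changes by a form of valuation at least $pN-O(1)$. This is absurd for large $N$.

So $d\eta=0$. Now \eqref{Eq:Cartier} reads $b^*(\mathcal C\eta-\Ha\eta)=0$ for all $b$ in the disc, which gives $\mathcal C\eta=\Ha\eta$.

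\emph{Step 4: descent.} By Step 3, the kernel of $\omega$ in the absolute tangent bundle of $Y$ is closed under brackets and $p$th powers. It is complementary to the relative tangent bundle. By Cartier descent \cite[Theorem~5.1]{KatzNilp}, we have $Y=Y_1^{(p)}$ for a smooth genus one curve $Y_1$ over $F$. The composite $Y_1\to Y\to E$ is a twist of $[p]$, and its class $\xi_1$ lifts $\xi$.

The curve $Y_1$ is everywhere locally soluble over $\overline K(z)$. At a point $w$ of good reduction, $\omega$ is regular, so the descent applies to the smooth model of $Y$. Hence $Y_1$ has a smooth proper model over the strict henselization, and therefore a point. At a multiplicative point, Step 1 shows that the class of $Y_1$ comes from $H^1(\mu_p)$, where $\mu_p=\ker\Fr$. For a Tate curve the map $H^1(\mu_p)\to H^1(E)$ factors through $H^1(\mathbb G_m)=0$.

Thus $\xi_1$ gives a Galois invariant element of $\Sel_p$. By \eqref{Eq:Selmer}, $\xi$ vanishes over $\overline K(z)$. It then vanishes over $K^{\mathrm{sep}}(z)$, because $\ker\Ver$ is \'etale over $F$.

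The group $\ker\Ver$ has no nonzero point $P$ over $K^{\mathrm{sep}}(z)$. Indeed, $P^*\omega_0$ would be a global section of $\cM$, hence zero. Then $P$ would come from a point of order $p$ on $E$. But an elliptic surface with irreducible fibres and $\chi\geq1$ has no nonzero torsion section. By inflation-restriction, $\xi=0$.

So $Y=E^{(p)}$, and $\omega-\omega_0$ is a global section of $\cM$, hence zero. By \eqref{Eq:Horizontal} and (b), we get $Y_b(K)=\Fr(E_b(K))$ for $b\in\mathcal B\cap\cP'$. The image of this set is $pE_b(K)$, contradicting the definition of $\mathcal B$.
\end{proof}

\subsection{Proofs of Theorems~\ref{Thm:Twists} and~\ref{Thm:Main}}

\begin{proof}[Proof of Theorem~\ref{Thm:Twists}]
We may assume \eqref{Eq:Selmer}. Let finitely many covers of $X^\psi$ of degree at least two be given. Let $Z\to E$ be the normalized generic fibre of one of them. There are three cases.

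If $Z$ is not geometrically irreducible over $F$, then the cover factors rationally through a nontrivial cover of $\PP^1$. Its rational points lie over a thin, hence negligible, set of $b$.

If $Z$ is geometrically irreducible of geometric genus at least two, then so is $Z_b$ for almost all $b$. As it dominates $E_b$, it is non-isotrivial for almost all $b$. Then $Z_b(K)$ is finite by Samuel's theorem \cite{Samuel}.

In the remaining case, the normalization of $Z_{\overline F}$ is \'etale over $E_{\overline F}$. Since $Z\to E$ is separable, it is then itself \'etale, and so it is a twist of an \'etale isogeny. As all $E[\ell]$ are irreducible, it factors through a twist of $[\ell]$ for some prime $\ell\neq p$, or through a twist of $\Ver$. Let $m$ be the product of $p$ and the finitely many primes $\ell$ that occur.

An element of inertia at a place of $\Theta$ acts by $-1$ on the representation $W$ attached to $X^\psi$. So Theorem~\ref{Thm:RankOne} applies. A finite union of negligible sets is negligible. Hence there are infinitely many $b\in\cP_0$ such that $E_b(K)$ has rank one and $b$ avoids the exceptional sets above and those of Propositions~\ref{Prop:Tame} and~\ref{Prop:Wild}.

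For such a $b$, every point that lifts to a cover of the third kind lies in $\ell E_b(K)$ for some prime $\ell\mid m$. Let $P$ generate $E_b(K)$ modulo torsion. The points $aP$ with $a$ prime to $m$ lie in none of these subgroups. All but finitely many of them lift to none of our covers. As $b$ varies, they form a Zariski dense subset of $X^\psi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
After a finite extension of $K$, the given line $l_0$ is defined over $K$. After a further extension of constants, Theorem~\ref{Thm:Twists} applies to all ordinary nodal elliptic surfaces of height $\chi$ over $K$.

Project from a $K$-point of $l_0$. This makes $X$ birational to a family of surfaces $X_l$ over an open neighbourhood $N\subseteq\PP^{r-1}$ of $l_0$. After shrinking $N$, every $X_l$ is ordinary and nodal, and $h^1(X_l,\Omega^1)$ is bounded by some number $h$.

Choose a set $\Theta$ of $2^{12\chi}$ places of good reduction of $X_{l_0}$. Choose distinct quadratic characters $\psi_0,\dots,\psi_h$ that ramify at all of them, and let $K'/K$ be the extension that they cut out.

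The points $l\in N(K)$ that are close to $l_0$ at the places of $\Theta$ form a non-thin set. For each of them, $X_l$ has good reduction at $\Theta$. By Theorem~\ref{Thm:Twists}, some $X_l^{\psi_i}$ has the Hilbert property over $K$.

Non-thin sets remain non-thin over finite separable extensions \cite[Proposition~3.2.1]{Serre}. So $X_l$ has the Hilbert property over $K'$ for a non-thin set of $l\in N(K')$. A variety that is fibred with a non-thin set of fibres having the Hilbert property has that property itself \cite[Theorem~1.1]{BSFP}. This proves the theorem.
\end{proof}

\begin{remark}\label{Rem:General}
Ordinary nodal elliptic surfaces exist for all $p\geq5$ and $\chi\geq1$. Being nodal is a nonempty open condition on $(A,B)$. Frobenius acts on $H^2(X,\cO)=H^1(\PP^1,\cO(-\chi))$ by $\alpha\mapsto\Ha(A,B)\alpha^p$, so its determinant is a polynomial in the coefficients of $A$ and $B$. Evaluate it at $(af^2,bf^3)$, where $y^2=x^3+ax+b$ is ordinary and $\deg f=2\chi$. Up to a nonzero factor, the value is the Hasse--Witt determinant of $y^2=f$. This is nonzero for general $f$, since the generic hyperelliptic curve is ordinary.
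\end{remark}

\end{document}
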